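\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\pa{\partial}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{\Large\bf A gap theorem on the isoperimetric ratio over scalar-flat conformal classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact orientable irreducible three-manifold with boundary. Suppose that the supremum of the isoperimetric ratio over a scalar-flat conformal class on $M$ is close to the Euclidean isoperimetric constant. We prove that the Poisson kernels of the class form a space which is locally close to hyperbolic space, and that the subgroups of $\pi_1(M)$ of bounded rank are free. No curvature bound or Sobolev inequality is assumed. Consequently, the infimum of this invariant over all conformal classes is the Euclidean constant if and only if $M$ is a handlebody, and a uniform gap separates the unknot from all other knots.
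\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$ with nonempty boundary. The conformal class $[g]$ contains scalar-flat metrics exactly when the first Dirichlet eigenvalue $\lambda_1(L_g)$ of the conformal Laplacian is positive. For such classes, Hang, Wang and Yan \cite{HWY} introduced the invariant
\[
\Theta(M,g)=\sup\left\{\frac{\Vol(M,\tilde g)^{\frac1n}}{\Vol(\pa M,\tilde g)^{\frac1{n-1}}}:\ \tilde g\in[g],\ R_{\tilde g}=0\right\}.
\]
Its value $\Theta_0$ on the unit ball is the Euclidean isoperimetric constant \cite{HWY2}. They showed that
\begin{equation}\label{eq:HWY}
\Theta_0\le\Theta(M,g)<\infty,
\end{equation}
that a maximizing metric exists if the first inequality is strict, and they proposed:

\begin{conjecture}[\cite{HWY}]
The equality $\Theta(M,g)=\Theta_0$ holds only for the conformal class of the ball.
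\end{conjecture}

The strict inequality was obtained
\begin{itemize}
\item by Jin and Xiong \cite{JX}, for a nonumbilic boundary with $n\ge12$, and for an umbilic boundary along which the Weyl tensor is not identically zero with $n\ge10$;
\item by Chen, Jin and Ruan \cite{CJR}, in the same two situations with $n\ge9$ and $n\ge7$;
\item by Gluck and Zhu \cite{GZ}, for a Euclidean ball with a small concentric ball removed.
\end{itemize}

The conjecture and these results concern one conformal class at a time. They leave open what \emph{almost} equality in \eqref{eq:HWY} means, and on which manifolds it can occur. In other words, they give no information on the smooth invariant
\[
\Theta(M)=\inf\{\Theta(M,g):\ \lambda_1(L_g)>0\}.
\]
This is the counterpart of the Yamabe invariant, for which the first topological gap theorem among three-manifolds of positive scalar curvature is due to Bray and Neves \cite{BN}.

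In this paper, we answer both questions for irreducible three-manifolds. From now on $n=3$, so that $\Theta_0=(4\pi/3)^{1/3}(4\pi)^{-1/2}$. We assume that $M$ is orientable and irreducible, which means that every embedded sphere in its interior bounds a ball, and that $\lambda_1(L_g)>0$.

\begin{theorem}\label{thm:gap}
For every integer $k\ge1$ there is $\e_k>0$, depending only on $k$, such that if $\Theta(M,g)<\Theta_0+\e_k$, then every subgroup of $\pi_1(M)$ generated by $k$ elements is free.
\end{theorem}

\begin{theorem}\label{thm:class}
\begin{itemize}
\item[(i)] $\Theta(M)=\Theta_0$ if and only if $M$ is a handlebody.
\item[(ii)] There are closed orientable surfaces $\Sigma_j$ of genus at least two with $\Theta(\Sigma_j\times[0,1])\to\Theta_0$. In particular, $\e_k$ cannot be chosen independently of $k$.
\end{itemize}
\end{theorem}

The case $k=2$ already has two consequences. If $\Theta(M)<\Theta_0+\e_2$, then $\pi_1(M)$ contains no $\mathbb Z^2$, so the interior of $M$ carries a convex cocompact hyperbolic metric by Thurston's theorem \cite{Thurston}. Also, the exterior of a knot in $S^3$ has $\Theta(M)=\Theta_0$ if the knot is trivial, and $\Theta(M)\ge\Theta_0+\e_2$ otherwise.

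Theorem \ref{thm:gap} comes from a geometric stability theorem. Let $P_g(p,\xi)$ be the Poisson kernel of $L_g$. For $p$ in the interior $M^\circ$, let $f_p$ be the positive multiple of $P_g(p,\cdot)^{1/3}$ with $\int_{\pa M}f_p^4\,\ud A_g=4\pi$. Define $w$ and $D$ by
\[
w(p,q)=\frac1{4\pi}\int_{\pa M}f_pf_q^3\,\ud A_g=\sech\frac{D(p,q)}2,\qquad D(p,q)\ge0.
\]
These are continuous conformal invariants, and $D(p,p)=0$. On the ball, $D$ is the distance $d$ of hyperbolic space $\HH^3$. In general $D$ need not be symmetric.

\begin{theorem}\label{thm:stab}
For all $R,\delta>0$ there is a constant $\e_{R,\delta}>0$ with the following property. If $\Theta(M,g)<\Theta_0+\e_{R,\delta}$, then for every $p\in M^\circ$ there is a map $\Phi:\{q: D(p,q)\le R\}\to\HH^3$ such that
\[
|D(q,q')-d(\Phi(q),\Phi(q'))|\le\delta\quad\text{for all }q,q',
\]
and every point within distance $R$ of $\Phi(p)$ is within distance $\delta$ of the image of $\Phi$.
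\end{theorem}

Our first step is an integrated form of the monotonicity formulas for Green's functions of Munteanu--Wang \cite{MW}, Agostiniani--Mazzieri--Oronzio \cite{AMO} and Miao \cite{Miao}; see also Stern \cite{Stern}. Mazurowski and Yao used such formulas to estimate Yamabe quotients and to study their stability \cite{MY1,MY2,MY3}. The use of almost isometric coordinates outside a small set is inspired by Dong and Song \cite{DS}. Kernel embeddings like $p\mapsto f_p$ appear in \cite{BCG,LLS}. The main difficulty here is that we assume no bound on the Sobolev constant, and there is no asymptotically flat end of small mass to start from. We use the Green's functions of all poles at once, and propagate nondegeneracy from the boundary into the interior.

Section \ref{sec:overview} introduces the notation and outlines the argument. The proofs are given in Section \ref{sec:proofs}.

\section{An overview}\label{sec:overview}

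By conformal invariance we may assume $R_g=0$. For $p\in M^\circ$ let $u_p$ be the harmonic extension of $f_p$, and let $g_p=u_p^4g$. This metric is scalar-flat and its boundary has area $4\pi$. Since $P_g(q,\cdot)$ is a multiple of $f_q^3$, we have
\begin{equation}\label{eq:uw}
u_p(q)=w(p,q)\,u_q(q).
\end{equation}
The assumption on $\Theta(M,g)$ will be used only in the form
\begin{equation}\label{eq:hyp}
\Vol(M,g_p)\le\frac{4\pi}3+\e\qquad\text{for all }p\in M^\circ.
\end{equation}

Let $G_p$ be the Dirichlet Green's function of $g_p$, with $-\Delta_{g_p}G_p=4\pi\delta_p$. The Poisson kernel of $g_p$ at $p$ is proportional to $f_p^{-3}P_g(p,\cdot)$, which is constant. Hence $|\nabla G_p|_{g_p}=1$ on $\pa M$. With all derivatives taken in $g_p$, set
\[
x_p=\frac1{1+G_p},\qquad \sigma_p=|\nabla x_p|,\qquad T_p=\tfrac12\nabla^2(x_p^2)-\sigma_p^2g_p.
\]
We drop the index $p$ when there is no ambiguity. On $\pa M$ we have $x=\sigma=1$. Near $p$, $G_p=\alpha/\dist(p,\cdot)+\alpha'$ with $\alpha,\alpha'$ smooth and $\alpha(p)=1$. So $x^2$ is $C^2$ and $\sigma$ is Lipschitz. Since $1/x$ is harmonic away from $p$, for functions $\zeta$ of one variable we have
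\begin{equation}\label{eq:radial}
\Delta\zeta(x)=\sigma^2\Big(\zeta''+\frac2x\zeta'\Big),\qquad
\int_M\zeta(x)\,h\,\sigma^2\,\ud V_{g_p}=4\pi h(p)\int_0^1\zeta(s)s^2\,\ud s.
\end{equation}
Here $h$ is any $g_p$-harmonic function, and the second formula follows from Green's representation and the coarea formula. In particular $T$ is trace free. Also $x\nabla\sigma=T(\mathbf n,\cdot)$ where $\sigma>0$, with $\mathbf n=\nabla x/\sigma$.

To compare different poles we use the Loewner--Nirenberg metric. By \cite{LN,AM,ACF}, there is a positive solution of
\[
\Delta_gv=3v^5\quad\text{in }M^\circ,\qquad v\sqrt{2\dist_g(\cdot,\pa M)}\to1\quad\text{at }\pa M.
\]
Let $g_+=4v^4g$, with volume measure $\mu$. Set
\[
r_p=2\operatorname{artanh}x_p,\qquad U_p=\sech\frac{r_p}2=\sqrt{1-x_p^2},\qquad \tau_p=\frac{U_pv}{u_p},\qquad W_R(p)=\{r_p<R\}.
\]
The sets $W_R(p)$ are relatively compact in $M^\circ$, and connected by the maximum principle. We have
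\begin{equation}\label{eq:gplus}
g_+=\frac{4\tau_p^4}{(1-x_p^2)^2}\,g_p,\qquad m_p:=|\nabla r_p|_{g_+}=\sigma_p\tau_p^{-2}.
\end{equation}
Give $\R\oplus TM^\circ$ the Lorentzian metric $\la(c,X),(c',X')\ra=cc'-g_+(X,X')$. It is preserved by the connection
\[
\mathcal D_\xi(c,X)=\big(\xi c-g_+(X,\xi),\ \nabla^{g_+}_\xi X-c\,\xi\big),
\]
which is modelled on the tractor connection \cite{BEG}. Where $\sigma_p\sigma_q>0$, define
\[
I_p=\big(\cosh r_p,\ m_p^{-1}\nabla^{g_+}\cosh r_p\big),\qquad b_{pq}=\la I_p,I_q\ra.
\]
The vectors $I_p$, $I_q$ and $(1,0)$ lie on the unit hyperboloid of the fibre. The triangle inequality there gives
\begin{equation}\label{eq:triangle}
|r_p-r_q|\le\operatorname{arccosh}b_{pq}\le r_p+r_q.
\end{equation}
We likewise regard $\HH^3$ as the unit hyperboloid in $\R^{1,3}$, so that $\cosh d(a,a')=\la a,a'\ra$. We fix $o\in\HH^3$, write $B_R$ for the ball of radius $R$ about $o$, and put $U_a=\sech(d(a,\cdot)/2)$.

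On the Euclidean ball, $\sigma_p=\tau_p=1$, $T_p=0$, $g_+$ is hyperbolic, $r_p=d(p,\cdot)$, $D=d$ and $b_{pq}\equiv\cosh d(p,q)$. By M\"obius invariance it suffices to check this at $p=0$, where $x_p$ is the Euclidean radius. Our aim is to recover these identities approximately from \eqref{eq:hyp}.

We first show that each $I_p$ is almost parallel in an integral sense. Without a Poincar\'e inequality, this does not make $b_{pq}$ almost constant. But if four of the $I_q$ are independent on a set of definite measure, they give a local almost isometry to $\HH^3$, and we can use the Poincar\'e inequality of $\HH^3$ instead. This yields the hyperbolic picture around $p$, and with it independent quadruples around all nearby points. Independence holds near $\pa M$, and therefore spreads over $M^\circ$.

To pass from geometry to topology we quote two results. Hyperbolicity refers to Gromov's four-point condition.
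\begin{itemize}
\item[(CH)] (Gromov; see \cite[Theorem A.1]{Coulon}.) Let $\varrho>10^7\delta$. Suppose that every ball of radius $\varrho$ in a length space is $\delta$-hyperbolic, and that the fundamental group is normally generated by loops of diameter at most $10^{-5}\varrho$. Then the space is $300\delta$-hyperbolic.
\item[(KW)] (Kapovich--Weidmann \cite[Theorem 1]{KW}.) For each $k$ there is $C(k)$ such that a $k$-generated group acting isometrically on a $\delta$-hyperbolic geodesic space, $\delta>0$, either is free or contains a nontrivial element of translation length at most $C(k)\delta$.
\end{itemize}

\section{Proofs}\label{sec:proofs}

\subsection{A volume inequality}

In this subsection all quantities refer to $g_p$.

\begin{proposition}\label{prop:vol}
For each regular value $s\in(0,1)$ of $x$, either $\Sigma_s=\{x=s\}$ is a sphere and $\{x\le s\}$ is a ball, or $\chi(\Sigma_s)\le0$. Moreover,
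\begin{equation}\label{eq:vol}
\begin{split}
\Vol(M,g_p)-\frac{4\pi}3\ge{}&\int_M(1-\sigma)^2(1+2\sigma)+\int_{\{\sigma>0\}}\frac{(1-x^2)|T|^2}{8x^2\sigma}\\
&+\frac\pi2\int_0^1(1-s^2)\big(2-\chi(\Sigma_s)\big)\,\ud s.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Suppose a component of $\Sigma_s$ is a sphere. It bounds a ball, which contains $p$, because otherwise $G=G_p$ would be constant in it. By the maximum principle $x<s$ inside the ball. Since $\{x<s\}$ is connected, it is the interior of the ball. If no component is a sphere, then $\chi(\Sigma_s)\le0$ by orientability.

Let $K$ denote the Gauss curvature of the level sets. As $R_{g_p}=0$, the Bochner formula and the Gauss equation give the identity of \cite{Stern},
\[
\Delta|\nabla G|=\frac{|\nabla^2G|^2}{2|\nabla G|}-K|\nabla G|\qquad\text{where }\nabla G\ne0.
\]
From $G=1/x-1$ we obtain $x^3\nabla^2G=-T+3\,\ud x\otimes\ud x-\sigma^2g_p$. Hence
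\[
|\nabla G|=\frac\sigma{x^2},\qquad x^6|\nabla^2G|^2=|T|^2-6\sigma^2T(\mathbf n,\mathbf n)+6\sigma^4.
\]
Away from $p$, the Bochner and Kato inequalities show that $\Delta|\nabla G|+C|\nabla G|$ is a nonnegative measure for some $C$. The integral of $|\nabla G|$ over the critical levels vanishes, by Sard's theorem and the coarea formula. So when we integrate a nonnegative function against $\Delta|\nabla G|$, discarding the critical levels can only decrease the result.

We apply this to $\psi=x^2(1-x^2)$. It satisfies $\Delta\psi=\sigma^2(6-20x^2)$, and $\psi=0$, $\pa_\nu\psi=-2$ on $\pa M$. It vanishes quadratically at $p$, so the pole contributes no boundary term. Green's formula and the Gauss--Bonnet theorem yield
\begin{align*}
8\pi+\int_M\sigma^3\Big(\frac6{x^2}-20\Big)\ge{}&\int_{\{\sigma>0\}}(1-x^2)\Big(\frac{|T|^2}{2x^2\sigma}-\frac{3\sigma T(\mathbf n,\mathbf n)}{x^2}+\frac{3\sigma^3}{x^2}\Big)\\
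&-2\pi\int_0^1(1-s^2)\chi(\Sigma_s)\,\ud s.
\end{align*}
The terms can be integrated separately because $\chi(\Sigma_s)\le2$. Since $\sigma T(\mathbf n,\mathbf n)=x\,\nabla x\cdot\nabla\sigma$, the term containing $T(\mathbf n,\mathbf n)$ equals
\[
3\int_M\sigma\operatorname{div}\big((x^{-1}-x)\nabla x\big)=3\int_M\sigma^3(x^{-2}-3).
\]
Using $\int_M\sigma^2=4\pi/3$ from \eqref{eq:radial}, we arrive at
\[
8\int_M(\sigma^2-\sigma^3)\ge\int_{\{\sigma>0\}}\frac{(1-x^2)|T|^2}{2x^2\sigma}+2\pi\int_0^1(1-s^2)\big(2-\chi(\Sigma_s)\big)\,\ud s.
\]
Finally, integrate the identity $1-\sigma^2=(1-\sigma)^2(1+2\sigma)+2(\sigma^2-\sigma^3)$ over $M$.
\end{proof}

\subsection{Comparison with the Loewner--Nirenberg metric}

We now consider a sequence $(M_i,g_i)$ satisfying \eqref{eq:hyp} with $\e\to0$, and suppress the index $i$. The letters $p,q,\dots$ stand for arbitrary sequences of points of $M_i^\circ$, and limits are taken as $i\to\infty$. Let $\|\cdot\|_t$ be the norm of $L^t(M,g_p)$. By \eqref{eq:vol},
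\begin{equation}\label{eq:small}
\|\sigma-1\|_3\to0,\qquad\|\sigma^2-1\|_{3/2}\to0,\qquad\int_{\{0<\sigma<2\}}(1-x^2)\big(|T|^2+|\nabla\sigma|^2\big)\,\ud V_{g_p}\to0.
\end{equation}

\begin{lemma}\label{lem:LN}
We have $\|\tau-1\|_6\to0$, and $\int_{\{x<s\}}|\nabla\tau|^2\,\ud V_{g_p}\to0$ for every $s<1$.
\end{lemma}

\begin{proof}
We work in $g_p$. Put $V=v/u_p$, $Y=1-x^2$ and $\varphi=Y^{-1/2}$. Then $\Delta V=3V^5$, and $\tau=V/\varphi$ is bounded on each $M_i$. By \eqref{eq:radial}, the functions $\varphi_\lambda=\lambda^{1/2}(\lambda^2-x^2)^{-1/2}$, $\lambda\ge1$, satisfy $\Delta\varphi_\lambda=3\sigma^2\varphi_\lambda^5$.

For $\lambda>1$ the function $z_\lambda=(\varphi_\lambda-V)_+$ has compact support in $M^\circ$. Testing the difference of the two equations with it gives
\[
\int z_\lambda^6\le\int(\varphi_\lambda^5-V^5)z_\lambda\le\int(1-\sigma^2)\varphi_\lambda^5z_\lambda\le C_\lambda\|\sigma^2-1\|_1\to0.
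\]
Now $(1-\tau)_+\le z_\lambda+(1-\varphi_\lambda/\varphi)$, where $0\le\varphi_\lambda/\varphi\le1$. By \eqref{eq:radial} and \eqref{eq:small}, $\int(1-\varphi_\lambda/\varphi)^2$ converges to the corresponding integral over the Euclidean ball, which tends to zero as $\lambda\downarrow1$. Therefore
\begin{equation}\label{eq:lower}
\|(1-\tau)_+\|_2\to0.
\end{equation}

Next let $z=V-\varphi=\varphi(\tau-1)$, so that $\Delta z=3(V^5-\varphi^5)+3(1-\sigma^2)\varphi^5$. For $\lambda<1$ the function $\eta=(\lambda^2-x^2)_+^3$ satisfies $\Delta\eta\le24\sigma^2Y$. Multiply the equation by $\eta z$, integrate, and let $\lambda\uparrow1$. We obtain
\[
\int Y^3|\nabla z|^2+3\int(\tau^5-1)(\tau-1)\le12\int\sigma^2(\tau-1)^2+3\int|\sigma^2-1|\,|\tau-1|.
\]
For $\tau\ge1$ we have $\tau^5-1\ge5(\tau-1)+(\tau-1)^5$. It follows that, for all $\tau>0$,
\[
3(\tau^5-1)(\tau-1)-12(\tau-1)^2\ge3(\tau-1)^6-15(1-\tau)_+^2.
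\]
By H\"older's inequality,
\[
\int Y^3|\nabla z|^2+3\|\tau-1\|_6^6\le15\|(1-\tau)_+\|_2^2+C\|\sigma^2-1\|_{3/2}\big(1+\|\tau-1\|_6^2\big).
\]
So the left side tends to zero, by \eqref{eq:small} and \eqref{eq:lower}. The gradient estimate follows from $|\nabla\tau|\le|\nabla z|+\sigma|\tau-1|/Y$ and the bound on $\|\sigma\|_3$.
\end{proof}

From here on, norms and convergence in measure refer to $g_+$ and $\mu$. Points at which a quantity is undefined are counted as exceptional.

\begin{lemma}\label{lem:est}
For all sequences $p,q$ and all $R>0$ the following hold.
\begin{itemize}
\item[(i)] $\mu(W_R(p))\to\vol B_R$, \ $\int_{W_R(p)}U_p^6\,\ud\mu\to\int_{B_R}U_o^6$, \ and \ $\int_MU_p^6\,\ud\mu\to\int_{\HH^3}U_o^6=\frac{32\pi}3$.
\item[(ii)] $\sigma_p,\tau_p\to1$ in measure on $W_R(p)$, and
\[
\int_{W_R(p)\cap\{\frac12<\sigma_p,\tau_p<2\}}\big(|\nabla\sigma_p|^2+|\nabla\tau_p|^2+|\mathcal DI_p|^2\big)\,\ud\mu\to0.
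\]
\item[(iii)] $\displaystyle w(q,p)=\frac3{32\pi}\int_MU_qU_p^5\,\ud\mu+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:gplus}, $\ud\mu=8\tau^6Y^{-3}\ud V_{g_p}$. Both $\tau^6$ and $\sigma^2$ tend to $1$ in $L^1(g_p)$. Together with \eqref{eq:radial}, this gives (i) and the convergence in measure.

Let $c=\cosh r_p=2/Y-1$ and $\hat g=4Y^{-2}g_p$. The conformal change formula for the Hessian gives
\[
\nabla^2_{\hat g}\,c=\sigma^2c\,\hat g+4Y^{-2}T.
\]
On the set in (ii), the metrics $g_p$, $\hat g$ and $g_+=\tau^4\hat g$ are uniformly equivalent. There we get $\nabla^2_{g_+}c=m^2c\,g_++4Y^{-2}T+O(|\nabla\tau|)$, and hence
\[
|\mathcal DI_p|\le C_R\big(|T|+|\nabla\sigma|+|\nabla\tau|+|\sigma-1|+|\tau-1|\big).
\]
So (ii) follows from \eqref{eq:small} and Lemma \ref{lem:LN}.

The function $h=u_q/u_p$ is $g_p$-harmonic, $h(p)=w(q,p)$ by \eqref{eq:uw}, and $\|h\|_6^6=\Vol(M,g_q)$ is bounded. By \eqref{eq:radial} and \eqref{eq:small},
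\[
\frac{4\pi}3w(q,p)=\int h\sigma^2\,\ud V_{g_p}=\int h\,\ud V_{g_p}+o(1)=\frac18\int\frac{u_q}v\Big(\frac{u_p}v\Big)^5\ud\mu+o(1).
\]
Since $\int|u_p/v-U_p|^6\ud\mu=8\|\tau_p-1\|_6^6\to0$, and likewise for $q$, we obtain (iii).
\end{proof}

For the constant sequence given by the ball, (iii) is the identity
\begin{equation}\label{eq:model}
\frac3{32\pi}\int_{\HH^3}U_aU_{a'}^5=\sech\frac{d(a,a')}2.
\end{equation}

Fix $p$ and write $W_R=W_R(p)$. We call a sequence of functions $\theta:M^\circ\to[0,1]$ \emph{slowly varying} if, for every $R$, it is locally Lipschitz on $W_R$ for large $i$ and $\int_{W_R}|\nabla\theta|\,\ud\mu\to0$. Products of slowly varying sequences are slowly varying.

Here is the main example. Let $0<\delta<1/2$ and $\beta(t)=(1-|t|/\delta)_+$. Given sequences $q_0=p,q_1,\dots,q_k$ and a fixed matrix $A$, put
\begin{equation}\label{eq:cutoff}
\theta_{A,\delta}=\prod_j\beta(\sigma_{q_j}-1)\,\beta(\tau_{q_j}-1)\prod_{j,l}\beta(b_{q_jq_l}-A_{jl}),
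\end{equation}
with the value $0$ where some $\sigma_{q_j}$ vanishes. On $W_R\cap\{\theta_{A,\delta}>0\}$ all the $r_{q_j}$ are bounded, by \eqref{eq:triangle}. There $|\nabla b_{q_jq_l}|\le C(|\mathcal DI_{q_j}|+|\mathcal DI_{q_l}|)$. Thus $\theta_{A,\delta}$ is slowly varying, by Lemma \ref{lem:est}(i) and (ii).

\subsection{Local hyperbolic structure}

Fix linearly independent points $e_0=o,e_1,e_2,e_3\in B_{1/2}$, and let
\[
\kappa=\tfrac12\min\big\{|\det\la e_j,e_l\ra|,\ \vol B_1\big\}.
\]
We say that $p\in M^\circ$ is \emph{good} if there are points $q_0=p,q_1,q_2,q_3$ such that the set
\[
E=\big\{\sigma_{q_j}>0\text{ and }r_{q_j}<2\text{ for all }j,\quad|\det(b_{q_jq_l})|\ge\kappa\big\}
\]
has $\mu(E)\ge\kappa$. In the next three statements, $p$ is a sequence of good points and the $q_j$ are as in this definition.

\begin{proposition}\label{prop:chart}
After passing to a subsequence, there are linearly independent points $a_0=o,a_1,a_2,a_3\in\HH^3$ and Borel maps $F:M^\circ\to\HH^3$ such that, for every $R$:
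\begin{itemize}
\item[(a)] $b_{q_jq_l}\to\la a_j,a_l\ra$ in measure on $W_R$, and $F_\#(\mu|_{W_R})\to\vol|_{B_R}$ in total variation;
\item[(b)] if $\theta$ is slowly varying and $\liminf\int_{W_{R_0}}\theta\,\ud\mu>0$ for some $R_0$, then $\mu(W_R\cap\{\theta=0\})\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the map $F$.} Push $\mu|_E$ forward by the matrix $(b_{q_jq_l})$. The resulting measures have bounded mass at least $\kappa$, and live on a fixed compact set of invertible matrices. Pass to a weakly convergent subsequence, and choose $A$ in the support of the limit. As an invertible limit of Gram matrices of points of $\HH^3$, it has the form $A_{jl}=\la a_j,a_l\ra$ with $a_0=o$ and the $a_j$ independent. By the choice of $A$ and Lemma \ref{lem:est}(ii),
\begin{equation}\label{eq:mass}
\liminf\int_{W_2}\theta_{A,\delta}\,\ud\mu>0\qquad\text{for every }\delta.
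\end{equation}
Let $(A^{jl})$ be the inverse matrix. Define
\[
Z=\sum A^{jl}\cosh r_{q_j}\,a_l,\qquad \Lambda J=\sum A^{jl}\la J,I_{q_j}\ra\,a_l\quad(J\in\R\oplus TM^\circ),
\]
so that $Z=\Lambda(1,0)$. Let $F=Z/\sqrt{\la Z,Z\ra}$ where $Z$ is future timelike, and $F=o$ elsewhere.

Fix $R>3$ and let $\delta$ be small depending on $R$. On the open set $W_{R+3}\cap\{\theta_{A,2\delta}>0\}$, the $I_{q_j}$ form a bounded basis with Gram matrix $A+O(\delta)$, and $m_{q_j}=1+O(\delta)$. Therefore
\begin{equation}\label{eq:Lambda}
\la\Lambda J,\Lambda J'\ra=\la J,J'\ra+O(\delta)|J||J'|,\qquad\ud Z(\xi)=-\Lambda(0,\xi)+O(\delta)|\xi|,
\end{equation}
with constants depending on $R$ and $A$. Also $\la Z,o\ra=\cosh r_p$. Thus, on this set, $F$ is a $C^1$ local diffeomorphism with
\begin{equation}\label{eq:F}
|\ud F(\xi)|=(1+O(\delta))|\xi|,\qquad d(o,F)=r_p+O(\sqrt\delta).
\end{equation}

\emph{Step 2: a covering property.} Let $\theta$ be slowly varying, and suppose that $\psi=\theta\,\theta_{A,\delta}$ satisfies $\liminf\int_{W_{R-1}}\psi\,\ud\mu>0$. For $a\in B_R$ define
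\[
\psi_*(a)=\sum_{y\in W_{R+2},\ F(y)=a}\psi(y).
\]
By \eqref{eq:F}, the part of $\operatorname{supp}\psi\cap W_{R+2}$ lying over $\overline{B_R}$ is a compact subset of $W_{R+1}$, and $F$ is a local diffeomorphism near it. So $\psi_*$ is locally a finite sum of Lipschitz functions. By the area formula,
\[
\int_{B_R}|\nabla\psi_*|\le C\int_{W_{R+2}}|\nabla\psi|\,\ud\mu\to0,\qquad\liminf\int_{B_R}\psi_*>0.
\]
The Poincar\'e inequality on $B_R$ shows that $\psi_*$ differs by $o(1)$ in $L^1$ from a constant that is bounded away from zero. Hence $\vol(B_R\cap\{\psi_*=0\})\to0$. That is, $F(W_{R+2}\cap\{\psi>0\})$ covers almost all of $B_R$. Using \eqref{eq:F} and the area formula again, we get, uniformly for Borel sets $B\subset B_R$,
\begin{equation}\label{eq:cover}
\mu\big(W_R\cap\{\psi>0\}\cap F^{-1}(B)\big)\ge\vol B-C_R\sqrt\delta-o(1).
\end{equation}
Since $\mu(W_R)\to\vol B_R$, it follows that
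\begin{equation}\label{eq:fill}
\mu(W_R\cap\{\psi=0\})\le C_R\sqrt\delta+o(1).
\end{equation}

\emph{Step 3.} By \eqref{eq:mass} we may take $\theta=1$ and $\delta$ arbitrarily small. Then \eqref{eq:fill} gives the first part of (a). The second part follows from \eqref{eq:cover} and $\mu(W_R)\to\vol B_R$. By \eqref{eq:triangle} and Lemma \ref{lem:est}(ii), we now have $\theta_{A,\delta}\to1$ in measure on each $W_R$, for every $\delta$. So Step 2 applies to any $\theta$ as in (b), with any $R>R_0+3$ and any small $\delta$, and \eqref{eq:fill} gives (b). Finally, the statements for large $R$ imply those for small $R$, by \eqref{eq:F}.
\end{proof}

We say that a sequence $q$ has \emph{position} $a\in\HH^3$ if $b_{qq_j}\to\la a,a_j\ra$ in measure on every $W_R$, for $j=0,\dots,3$. In particular $q_j$ has position $a_j$.

\begin{lemma}\label{lem:pos}
If $D(p,q)$ is bounded, then a subsequence of $q$ has a position. If $q,q'$ have positions $a,a'$, then $D(q,q')\to d(a,a')$, and
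\begin{equation}\label{eq:pos}
r_q-d(a,F)\to0,\qquad b_{qq'}\to\cosh d(a,a')\qquad\text{in measure on every }W_R.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $w(p,q)$ is bounded below. By Lemma \ref{lem:est}(i), (iii) and H\"older's inequality, there is $R_0$ with $\liminf\mu(W_{R_0}\cap W_{R_0}(q))>0$. On this intersection, outside a set of measure $o(1)$, the vector $(b_{qq_j})_j$ is defined and bounded. Pass to a subsequence, and choose a point $(t_j)_j$ in the support of its limiting distribution. Enlarge $A$ by the entries $t_j$ and the diagonal entry $1$. The cutoff \eqref{eq:cutoff} for the five points $q_0,\dots,q_3,q$ then satisfies the hypothesis of Proposition \ref{prop:chart}(b), for every $\delta$. Hence $b_{qq_j}\to t_j$ in measure on every $W_R$.

Define $a\in\R^{1,3}$ by $\la a,a_j\ra=t_j$. Then $\Lambda I_q\to a$ in measure. By \eqref{eq:Lambda}, $\la a,a\ra=1$, and $\la a,o\ra=t_0\ge1$. So $a\in\HH^3$ is a position of $q$.

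For any $q,q'$ with positions $a,a'$, formula \eqref{eq:pos} follows from \eqref{eq:Lambda}, since $\cosh r_q=\la I_q,(1,0)\ra$ and $b_{qq'}=\la I_q,I_{q'}\ra$. With Proposition \ref{prop:chart}(a), it gives
\[
\int_{W_R}U_qU_{q'}^5\,\ud\mu\to\int_{B_R}U_aU_{a'}^5.
\]
Taking $q'=q$ and using Lemma \ref{lem:est}(i), we see that $\lim_{R\to\infty}\limsup\int_{M\setminus W_R}U_q^6\,\ud\mu=0$, and the same holds for $q'$. Lemma \ref{lem:est}(iii) and \eqref{eq:model} now give $w(q,q')\to\sech(d(a,a')/2)$.
\end{proof}

\begin{lemma}\label{lem:dense}
Every point of $\HH^3$ is the position of some sequence. For all $R,\delta>0$, the conclusion of Theorem \ref{thm:stab} holds at $p$ for large $i$.
\end{lemma}

\begin{proof}
For $D(p,q)\le R$, let $\Phi(q)\in\HH^3$ be the normalization of the vector $\sum A^{jl}\cosh D(q_j,q)\,a_l$. If $q$ has position $a$, this vector converges to $a$, by Lemma \ref{lem:pos}. Every sequence in the domain has a position along a subsequence. Hence $\Phi$ is defined and continuous for large $i$, $\Phi(p)\to o$, and
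\begin{equation}\label{eq:GH}
\sup_{q,q'}|D(q,q')-d(\Phi(q),\Phi(q'))|\to0.
\end{equation}
For the same reason, if $\Phi(q)\to a$, then $q$ has position $a$. It remains to show that every point of the sphere $S_t=\pa B_t$, $0<t\le R$, is such a limit.

Let $c=\sech(t/2)$ and $\Omega=\{y:w(p,y)>c\}$. As $y\to\pa M$ the Poisson kernel concentrates, so $u_y(y)$, which is a constant times $\|P_g(y,\cdot)\|_{L^{4/3}}$, tends to infinity. By \eqref{eq:uw}, $\Omega$ is relatively compact in $M^\circ$. Let $\nu$ be the harmonic measure of $\Omega$ at $p$ for the metric $g_p$. The function $u_q/u_p$ is $g_p$-harmonic, and equals $w(q,\cdot)/c$ on $\pa\Omega$. Thus
\[
\int w(q,y)\,\ud\nu(y)=c\,w(q,p)\qquad\text{for all }q\in M^\circ.
\]
Integrate this in $q$ against $\nu$, and use \eqref{eq:GH}. We find that any weak limit $\nu_\infty$ of $\Phi_\#\nu$ is a probability measure on $S_t$ with
\[
\mathcal E(\nu_\infty):=\iint\sech\frac{d(a,a')}2\,\ud\nu_\infty(a)\,\ud\nu_\infty(a')=c^2.
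\]
Let $\nu_0$ be the uniform probability measure on $S_t$. In the ball model, $U_a/U_o$ is a Euclidean harmonic function. Hence $\int U_a\,\ud\nu_0=c\,U_a(o)=c^2$ for every $a\in S_t$. It follows that $\mathcal E(\nu_\infty-\nu_0)=0$.

Identify $S_t$ with the unit sphere of $\R^3$. By the law of cosines, the kernel of $\mathcal E$ is $(\alpha-\alpha'\,\xi\cdot\xi')^{-1/2}$ with $\alpha>\alpha'>0$. This is a power series in $\xi\cdot\xi'$ with positive coefficients. So $\mathcal E(\nu_\infty-\nu_0)$ is a positive combination of the numbers $|\int\xi^{\otimes k}\,\ud(\nu_\infty-\nu_0)|^2$, $k\ge0$. All of them vanish, and therefore $\nu_\infty=\nu_0$. Thus $\Phi_\#\nu\to\nu_0$, whose support is all of $S_t$.
\end{proof}

\begin{lemma}\label{lem:good}
If \eqref{eq:hyp} holds with $\e$ below an absolute constant, then every point of $M^\circ$ is good.
\end{lemma}

\begin{proof}
First, for any fixed $(M,g)$, all points close to $\pa M$ are good. Indeed, let $p\to\pa M$, and dilate $g$ so that $p$ has distance one from the boundary. The dilated manifolds converge smoothly to the half-space $\{y_3\ge0\}$. Green's functions with poles in a compact subset of $\{y_3>0\}$ converge locally smoothly away from the pole, up to the boundary. The standard bound $P_g(q,\xi)\le C\dist(q,\pa M)\dist(q,\xi)^{-3}$ is invariant under dilations. It gives the convergence of $f_q$ and $u_q$ by dominated convergence. The boundary asymptotics of $v$ give $v\to(2y_3)^{-1/2}$. So $r_q$, $b_{qq'}$ and $\mu$ converge to their hyperbolic counterparts. Let $q_0=p,q_1,q_2,q_3$ converge to an isometric copy of $e_0,\dots,e_3$. Then $E$ eventually contains almost all of the hyperbolic unit ball about $p$, so $p$ is good.

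Second, we claim that for small $\e$, if $p$ is good and $D(p,p')\le1$, then $p'$ is good. Otherwise take a sequence of counterexamples with $\e\to0$. Along a subsequence, $p'$ has a position $a'$. By Lemma \ref{lem:dense} there are sequences $q_0'=p',q_1',q_2',q_3'$ whose positions form an isometric copy of $e_0,\dots,e_3$. Let $B$ be the unit ball about $a'$. By \eqref{eq:pos}, the set $E$ of this quadruple contains $W_3\cap F^{-1}(B)$ up to measure $o(1)$. The measure of the latter set tends to $\vol B_1\ge2\kappa$. So $p'$ is good for large $i$, a contradiction.

By the claim and the continuity of $D$, the set of good points is open and closed in $M^\circ$. It is nonempty, and $M^\circ$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
A sequence of counterexamples with $\Theta(M_i,g_i)\to\Theta_0$ satisfies \eqref{eq:hyp} with $\e\to0$. By Lemma \ref{lem:good} the base points are eventually good. This contradicts Lemma \ref{lem:dense}.
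\end{proof}

\subsection{The fundamental group}

Let $\mathcal X$ be the graph with vertex set $M^\circ$, in which distinct points $p,q$ are joined by an edge of length one if $D(p,q)\le1$ and $D(q,p)\le1$. Let $\mathcal Y$ be obtained from $\mathcal X$ by filling in all triangles. Since $D$ is continuous and vanishes on the diagonal, fine subdivision of paths and homotopies shows that $\mathcal Y$ is connected and defines a homomorphism $\iota:\pi_1(M)\to\pi_1(\mathcal Y)$.

\begin{lemma}\label{lem:inj}
If \eqref{eq:hyp} holds with $\e$ below an absolute constant, then $\iota$ is injective.
\end{lemma}

\begin{proof}
By \eqref{eq:vol}, for each $p$ there is a regular value $s_p\ge1-\sqrt\e$ whose level set is a sphere. Then $N_p=\{x_p<s_p\}$ is an open ball, and it contains $W_R(p)$ as soon as $\e$ is small depending on $R$. Each lift $\tilde p$ of $p$ to the universal cover of $M$ determines a section $\mathsf s_{\tilde p}$ of the covering over $N_p$, with $\mathsf s_{\tilde p}(p)=\tilde p$. We claim that for small $\e$ and adjacent $p,q$:
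\begin{itemize}
\item[(1)] $\mu(W_2(p)\cap W_2(q))>3$;
\item[(2)] for each $\tilde p$ there is a lift $\tilde q$ such that $\mathsf s_{\tilde q}$ is defined and equal to $\mathsf s_{\tilde p}$ on $W_2(p)$, outside a set of measure at most $1$.
\end{itemize}
Suppose not, and take a sequence of counterexamples with $\e\to0$. We may assume that $p$ is good and that $q$ has a position $a\in\overline{B_1}$. Since $\vol B_1>5$, (1) holds for large $i$ by \eqref{eq:pos}. So (2) fails.

The set $N_p\cap N_q$ contains $W_2$ up to measure $o(1)$. It is the disjoint union of the open sets $\{\mathsf s_{\tilde p}=\mathsf s_{\tilde q}\}$, as $\tilde q$ runs over the lifts of $q$. As (2) fails, some union $O$ of these sets satisfies $\mu(W_2\cap O)\ge1/4$ and $\mu(W_2\setminus O)\ge1/4$. Let $\theta$ be the cutoff \eqref{eq:cutoff} for the pair $p,q$ and the Gram matrix of $o,a$. It tends to $1$ in measure on $W_2$. For each $R$, the set $W_R\cap\operatorname{supp}\theta$ lies in $N_p\cap N_q$ for large $i$, by \eqref{eq:triangle}, and there $\mathbf 1_O$ is locally constant. So $\mathbf 1_O\theta$ is slowly varying. This contradicts Proposition \ref{prop:chart}(b), and proves the claim.

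Sections belonging to different lifts of the same point differ everywhere. Thus $\tilde q$ in (2) is unique, and we obtain a transport of lifts along edges which commutes with deck transformations. Suppose that $p,q,q'$ are pairwise adjacent or equal. By (1), some point of $W_2(p)\cap W_2(q)$ avoids the three exceptional sets for $(p,q)$, $(q,q')$ and $(p,q')$. Hence transport from $p$ to $q'$ through $q$ equals direct transport. It follows that transport along an edge path depends only on its homotopy class in $\mathcal Y$.

Finally, if $q$ is close enough to $p$ in $M$, then $q\in W_2(p)\subset W_3(q)\subset N_q$. As $W_2(p)$ is connected, $\mathsf s_{\tilde p}=\mathsf s_{\tilde q}$ on $W_2(p)$ for $\tilde q=\mathsf s_{\tilde p}(q)$. So transport along a finely subdivided path is ordinary path lifting. A loop in the kernel of $\iota$ therefore lifts to a closed loop, and is null-homotopic.
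\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\ell$ be a large integer, to be chosen depending on $k$. Assume that $\Theta(M,g)$ is so close to $\Theta_0$ that Lemma \ref{lem:inj} applies, and that Theorem \ref{thm:stab} applies with $R=20\ell$ and $\delta=1/100$. Fix a vertex $p$ with its map $\Phi$.

If $D(p,q)\le R-1$ and $q'$ is adjacent to $q$, then $D(q,p)\le R$, and the map centred at $q$ shows that $D(p,q')\le D(p,q)+1+3\delta$. So the domain of $\Phi$ contains all vertices within $\mathcal X$-distance $6\ell$ of $p$. For vertices $q,q'$ within $\mathcal X$-distance $3\ell$ of $p$, we have
\[
\frac{d(\Phi(q),\Phi(q'))}{1+\delta}\le d_{\mathcal X}(q,q')\le2\,d(\Phi(q),\Phi(q'))+1.
\]
For the first inequality, apply $\Phi$ to a shortest edge path. For the second, divide the hyperbolic segment into pieces of length at most $1/2$, and approximate the division points by points of the image of $\Phi$. Thus $\Phi$ maps geodesics between points of the $\ell$-ball about $p$ to quasi-geodesics with absolute constants. By the stability of quasi-geodesics in $\HH^3$, this ball is $\delta_0$-hyperbolic for an absolute constant $\delta_0>0$.

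Every edge loop in the $3\ell$-ball about $p$ is contractible in $\mathcal Y$. To see this, first insert approximate midpoints, so that the images of consecutive vertices are at distance less than $3/5$. Then move the images towards $\Phi(p)$ along geodesics, in steps of length at most $1/10$. This does not increase their mutual distances. Approximating by points of the image of $\Phi$, we get a sequence of edge loops ending with a constant one, in which consecutive loops cobound a strip of triangles.

Let $\widetilde{\mathcal X}$ be the $1$-skeleton of the universal cover of $\mathcal Y$. By the last paragraph, its balls of radius $\ell-1$ project isometrically to $\mathcal X$, and each nontrivial element of $\pi_1(\mathcal Y)$ moves every point by at least $\ell-1$. The fundamental group of $\widetilde{\mathcal X}$ is normally generated by triangles. For large $\ell$, (CH) shows that $\widetilde{\mathcal X}$ is $300\delta_0$-hyperbolic. If also $\ell-1>300\delta_0C(k)$, then (KW) shows that every $k$-generated subgroup of $\pi_1(\mathcal Y)$ is free. Since $\pi_1(M)$ embeds in $\pi_1(\mathcal Y)$, the proof is complete.
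\end{proof}

\subsection{Handlebodies and products}

Let $\Sigma=\HH^2/\Gamma$ be a complete orientable hyperbolic surface of finite type without cusps. Then $\Gamma$ acts conformally on the closed three-ball. Removing the limit set and taking the quotient gives a compact conformal manifold $(M_\Gamma,[g])$. It is $\Sigma\times[0,1]$ if $\Sigma$ is closed, and a handlebody of genus $k$ if $\Gamma$ is free of rank $k$.

\begin{lemma}\label{lem:upper}
We have $\lambda_1(L_g)>0$, and $\Theta(M_\Gamma,g)\to\Theta_0$ as the systole of $\Sigma$ tends to infinity.
\end{lemma}

\begin{proof}
Write the points of the half-space as $(y_1,\rho\sin t,\rho\cos t)$, with $t\in J=[-\pi/2,\pi/2]$. The metric $g_0=\rho^{-2}|\ud y|^2$ is the product metric on $\HH^2\times J$. It descends to $\Sigma\times J$, which is $M_\Gamma$ with finitely many boundary circles removed, and there $g\le Cg_0$. We have $L_{g_0}=-\Delta-1/4$, which is at least $3/4$ under Dirichlet conditions. Hence $\lambda_1(L_g)>0$.

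A scalar-flat metric in $[g]$ has the form $u^4g_0$, with $u$ bounded and $L_{g_0}u=0$. Bounded solutions on $\HH^2\times J$ are determined by their boundary values, because $\cos(3t/4)\cosh^{1/8}d(z_0,\cdot)$, for fixed $z_0\in\HH^2$, is a positive supersolution tending to infinity. So $u=\mathcal Pf$, where $f$ is the boundary value of $u$ and $\mathcal P$ is given on the universal cover by the transformed Euclidean Poisson kernel
\[
\big((z,t),(z',\pm\tfrac\pi2)\big)\mapsto\frac{\cos t}{2\pi\,(2\cosh d(z,z')\mp2\sin t)^{3/2}}.
\]
On $\HH^2\times J$ this operator has norm $S=\Theta_0^{1/2}$ from $L^4$ to $L^6$, by \cite{HWY2} and conformal invariance. We must show that its norm on $\Sigma\times J$ is at most $S+o(1)$. Let $f\ge0$ with $\int f^4=1$.

Fix $L\ge1$, and write $\mathcal P=\mathcal P_1+\mathcal P_2$, where $\mathcal P_2$ is the part of the kernel with $d(z,z')\ge L$. That part is at most $Ce^{-3d/2}$, while area in $\HH^2$ grows like $e^d$. If the systole is at least $2$, the kernel of $\mathcal P_2$ on the quotient is therefore bounded by $Ce^{-L/2}$, and so are its integrals in either variable. Hence $\|\mathcal P_2f\|_6\le Ce^{-L/2}$.

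For $V\subset\Sigma$ let $m(V)$ be the integral of $f^4$ over $V\times\pa J$. If an open connected set $V$ lifts to $\HH^2$ and contains the $L$-neighbourhood of $V'$, then
\begin{equation}\label{eq:local}
\int_{V'\times J}(\mathcal P_1f)^6\le S^6m(V)^{3/2}.
\end{equation}
Fix $\eta>0$ and let $Q=\{z:m(B(z,L+1))\ge\eta\}$. The $L$-neighbourhood of $Q$ is covered by at most $1/\eta$ balls of radius $3L+2$. If the systole is large depending on $L$ and $\eta$, each component of their union lifts to $\HH^2$. By \eqref{eq:local}, the integral of $(\mathcal P_1f)^6$ over $Q\times J$ is at most $S^6$.

Cover $\Sigma\setminus Q$ by unit balls whose centres $z_j\notin Q$ are $1$-separated. The balls $B(z_j,L+1)$ have overlap bounded in terms of $L$. By \eqref{eq:local}, the remaining integral is at most
\[
S^6\eta^{1/2}\sum_jm(B(z_j,L+1))\le C_LS^6\eta^{1/2}.
\]
Altogether $\|\mathcal Pf\|_6\le S(1+C_L\eta^{1/2})^{1/6}+Ce^{-L/2}$. Choose $L$ large and then $\eta$ small, and recall \eqref{eq:HWY}.
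\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
If $\Theta(M)=\Theta_0$, apply Theorem \ref{thm:gap} with $k$ at least the rank of $\pi_1(M)$. It shows that $\pi_1(M)$ is free. A compact orientable irreducible three-manifold with nonempty boundary and free fundamental group is a handlebody \cite[Chapter 5]{Hempel}.

Conversely, the ball has $\Theta=\Theta_0$. For each $k\ge1$ there are Fuchsian Schottky groups of rank $k$ with arbitrarily large systole: replace the generators of a given one by high powers. So Lemma \ref{lem:upper} completes the proof of (i).

By residual finiteness, a closed hyperbolic surface has finite covers $\Sigma_j$ whose systoles tend to infinity. Lemma \ref{lem:upper} gives $\Theta(\Sigma_j\times[0,1])\to\Theta_0$. The groups $\pi_1(\Sigma_j)$ are finitely generated and not free, and (ii) follows.
\end{proof}

\begin{remark}
If $\Vol(M,g_p)=4\pi/3$ for one point $p$, then \eqref{eq:vol} gives $\nabla^2(x_p^2/2)=g_p$, so $(M,g_p)$ is the Euclidean unit ball. Thus the conjecture of Hang, Wang and Yan holds for the manifolds considered here. The constants $\e_k$ are obtained by contradiction and are not explicit.
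\end{remark}

\begin{remark}
The argument does not cover reducible manifolds or dimensions $n\ge4$. It needs the Gauss--Bonnet theorem and the bound $\chi(\Sigma_s)\le2$. For $p$ in the middle of a long cylinder $S^2\times[-L,L]$ this bound fails, and $\Vol(M,g_p)$ is close to $4\pi/(3\sqrt2)$. We expect, but do not prove, that a general compact orientable three-manifold with boundary has $\Theta(M)=\Theta_0$ exactly when it is a connected sum of handlebodies, spherical space forms and copies of $S^2\times S^1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMO} V. Agostiniani, L. Mazzieri and F. Oronzio, \textit{A Green's function proof of the positive mass theorem}, Comm. Math. Phys. 405 (2024).

\bibitem{ACF} L. Andersson, P. Chru\'sciel and H. Friedrich, \textit{On the regularity of solutions to the Yamabe equation and the existence of smooth hyperboloidal initial data for Einstein's field equations}, Comm. Math. Phys. 149 (1992), 587--612.

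\bibitem{AM} P. Aviles and R. McOwen, \textit{Complete conformal metrics with negative scalar curvature in compact Riemannian manifolds}, Duke Math. J. 56 (1988), 395--398.

\bibitem{BEG} T. Bailey, M. Eastwood and A. R. Gover, \textit{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. 24 (1994), 1191--1217.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \textit{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{BN} H. Bray and A. Neves, \textit{Classification of prime 3-manifolds with Yamabe invariant greater than $\mathbb{RP}^3$}, Ann. of Math. (2) 159 (2004), 407--424.

\bibitem{CJR} X. Chen, T. Jin and Y. Ruan, \textit{An existence theorem on the isoperimetric ratio over scalar-flat conformal classes}, arXiv:1910.01512.

\bibitem{Coulon} R. Coulon, \textit{Small cancellation theory and Burnside problem}, arXiv:1302.6933.

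\bibitem{DS} C. Dong and A. Song, \textit{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. 239 (2025).

\bibitem{GZ} M. Gluck and M. Zhu, \textit{An extension operator on bounded domains and applications}, arXiv:1709.03649.

\bibitem{HWY} F. Hang, X. Wang and X. Yan, \textit{An integral equation in conformal geometry}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1--21.

\bibitem{HWY2} F. Hang, X. Wang and X. Yan, \textit{Sharp integral inequalities for harmonic functions}, Comm. Pure Appl. Math. 61 (2008), 54--95.

\bibitem{Hempel} J. Hempel, \textit{3-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem{JX} T. Jin and J. Xiong, \textit{On the isoperimetric quotient over scalar-flat conformal classes}, Comm. Partial Differential Equations 43 (2018), 1737--1760.

\bibitem{KW} I. Kapovich and R. Weidmann, \textit{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata 98 (2003), 95--121.

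\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, \textit{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. 377 (2020), 19--67.

\bibitem{LN} C. Loewner and L. Nirenberg, \textit{Partial differential equations invariant under conformal or projective transformations}, in Contributions to Analysis, Academic Press, 1974, 245--272.

\bibitem{MY1} L. Mazurowski and X. Yao, \textit{The Yamabe invariant of $\mathbb{RP}^3$ via harmonic functions}, arXiv:2305.00854.

\bibitem{MY2} L. Mazurowski and X. Yao, \textit{On the stability of the Yamabe invariant of $S^3$}, arXiv:2402.00815.

\bibitem{MY3} L. Mazurowski and X. Yao, \textit{Euclidean domains with nearly maximal Yamabe quotient}, arXiv:2501.12347.

\bibitem{Miao} P. Miao, \textit{Mass, capacitary functions, and the mass-to-capacity ratio}, arXiv:2207.03467.

\bibitem{MW} O. Munteanu and J. Wang, \textit{Comparison theorems for three-dimensional manifolds with scalar curvature bound}, arXiv:2105.12103.

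\bibitem{Stern} D. Stern, \textit{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022), 259--269.

\bibitem{Thurston} W. Thurston, \textit{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982), 357--381.

\end{thebibliography}
\end{document}
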